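# The optimal range of Strichartz estimates on compact simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact simple Lie group of dimension $d$ and rank $r\ge2$. We prove that the scale-invariant $L^p$ Strichartz estimate for the Schrödinger equation on $G$ holds for $p>2+8/(d+r)$ and fails for $p<2+8/(d+r)$. We also determine the regularity threshold for every finite $p\ge2$. The main tool is an $L^{p'}\to L^p$ transference inequality from the maximal torus to $G$, which is uniform up to the walls of the Weyl chamber.

## 1. Introduction

Let $G$ be a compact connected semisimple Lie group of dimension $d$ and rank $r$, with the Killing metric. We study the estimate
$$\|e^{it\Delta}f\|_{L^p([0,1]\times G)}\le C\|f\|_{H^s(G)},\qquad 2\le p<\infty. \tag{1}$$
It is *scale-invariant* when $s=s_p:=\frac d2-\frac{d+2}p$.

### Known results

On tori, the scale-invariant estimate holds for $p>2+4/d$, by work of Bourgain [B2], Bourgain–Demeter [BD] and Killip–Vişan [KV]. For groups of rank one the optimal range is $p>4$ [BGT, He]. Huang and Sogge [HS] found the regularity threshold for all $p$ on Zoll manifolds.

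For $r\ge2$, Zhang proved the scale-invariant estimate for $p\ge 2+8/r$ in [Z1]. In [Z2] he extended it to
$$p>2+\frac{8(s_G-1)}{s_G\,r},\qquad s_G=\max_l\frac{2d_l}{d_l-r_l}, \tag{2}$$
where $d_l,r_l$ are the dimensions and ranks of the simple factors. To our knowledge, (2) is the best previous range for general $G$. Its threshold always exceeds $2+4/r$, and equals $2+4/r+4/d$ for simple $G$. It is noted in [Z2] that Gaussian beams rule out the range $p>2+4/d$, and the optimal range is left open.

### New results

Put
$$p_c=2+\frac8{d+r}.$$

**Theorem 1.** *Let $G$ be simple of rank $r\ge2$.*

*(a) For $p>p_c$, estimate (1) holds if and only if $s\ge s_p$.*

*(b) For $2\le p\le p_c$, estimate (1) holds if $s>\frac{d-r}2(\frac12-\frac1p)$ and fails if $s<\frac{d-r}2(\frac12-\frac1p)$. In particular, the scale-invariant estimate fails for $p<p_c$.*

For $SU(3)$ the threshold drops from $9/2$ to $14/5$. For $SU(n)$ it drops from about $2+4/n$ to about $2+8/n^2$.

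**Theorem 2.** *Let $G$ be semisimple of rank $r\ge2$. The scale-invariant estimate holds for $p>2+8/d$ and fails for $p<p_c$.*

Since $d\ge3r$, this improves (2) for every such group. The same tools improve the eigenfunction bounds of [Z2].

**Theorem 3.** *Let $-\Delta f=\lambda^2f$ with $\lambda\ge1$.*

*(a) Let $G$ be simple, and let $f$ lie in the span of the matrix coefficients of one irreducible representation. For $p\ge 2$ with $p\ne\frac{2(d+r)}{d-r}$,*
$$\|f\|_p\lesssim\lambda^{\max\{\frac{d-r}2(\frac12-\frac1p),\ \frac{d-r}2-\frac dp\}}\|f\|_2 .$$

*(b) Let $G$ be semisimple with $r\ge2$. For $p\ge2+\frac8{d-r}$,*
$$\|f\|_p\lesssim_\varepsilon\lambda^{\frac{d-2}2-\frac dp+\varepsilon}\|f\|_2 .$$

Part (a) is Marshall's sharp bound [M] without his regularity assumption on the spectral parameter. Without that assumption, [Z2] obtained it for $p>4d/(d-r)$. Part (b) was proved in [Z2] for $r\ge4$ and $p>2+\frac{8(s_G-1)}{s_Gr-3s_G+4}$.

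We do not decide the borderline regularity in Theorem 1(b), which includes the scale-invariant estimate at $p=p_c$. For non-simple groups we leave open the range $p_c\le p\le 2+8/d$.

### Method and credits

We cut the Schrödinger kernel of the maximal torus according to the distances to the root hyperplanes. Proposition 7 transfers each piece to $G$, which lets us apply the theorem of Bourgain and Demeter.

Transference goes back to Coifman and Weiss [CW]. In rank one, [HS] reduces Zoll surfaces to the circle by a microlocal decomposition. Our transference uses holomorphic extension to $G_{\mathbb C}$ and Lassalle's Gutzmer formula [L]. Cutting the Abel transform of a kernel, rather than the kernel itself, is also used in [HHH]. The removal of the $\varepsilon$-loss follows the scheme of [B1, KV], with a new fixed-time estimate.

## 2. Preliminaries

Upper bounds descend from finite covers, so in proving them we assume that $G$ is simply connected. Haar measures have mass one.

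Let $T$ be a maximal torus with Lie algebra $\mathfrak t\cong\mathfrak t^*$. We write $T$ additively, as a quotient of $\mathfrak t$, and $|y|$ is the distance to $0$ in $T$. Let $W$ be the Weyl group, $P$ the weight lattice and $P_+$ the set of strictly dominant weights. The letter $\alpha$ runs over the $m=(d-r)/2$ positive roots, and $\rho=\frac12\sum\alpha$. Rescaling the metric only rescales time, so we may assume $\langle P,P\rangle\subset\mathbb Z$ and let $t\in\mathbb T=\mathbb R/2\pi\mathbb Z$.

Put
$$d_\mu=\prod_\alpha\frac{\langle\alpha,\mu\rangle}{\langle\alpha,\rho\rangle},\qquad \delta(z)=\prod_\alpha2i\sin\frac{\langle\alpha,z\rangle}2 .$$
For $\mu\in P_+$, let $\chi_\mu$ be the character of highest weight $\mu-\rho$, and let $f_\mu=f*d_\mu\chi_\mu$. Then $-\Delta f_\mu=(|\mu|^2-|\rho|^2)f_\mu$, and $f_\mu$ extends holomorphically to $G_{\mathbb C}$. For finitely supported $W$-invariant $b$, Weyl's character formula gives
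$$\delta(z)\sum_{\mu\in P_+}b(\mu)d_\mu\chi_\mu(e^z)=\sum_{\mu\in P}b(\mu)d_\mu e^{i\langle\mu,z\rangle},\qquad z\in\mathfrak t_{\mathbb C}. \tag{3}$$

Let $N$ be a large power of $2$. Fix an even $\varphi\in C_c^\infty(\mathbb R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$, and put $\varphi_N(\mu)=\prod_\alpha\varphi(\langle\alpha,\mu\rangle/N)$. For a $W$-invariant function $\kappa$ on $T$, respectively on $\mathbb T\times T$, define
$$A_\kappa f=\sum_{\mu\in P_+}\varphi_N(\mu)^2\,\hat\kappa(\mu)f_\mu,\qquad \mathcal A_\kappa F(t)=\int_{\mathbb T}A_{\kappa(t-t')}F(t')\,dt'.$$
Set
$$k(t,y)=\sum_{\mu\in P}\varphi_N(\mu)^2e^{-it|\mu|^2+i\langle\mu,y\rangle},\qquad Uf(t)=\sum_{\mu\in P_+}\varphi_N(\mu)^2e^{-it|\mu|^2}f_\mu .$$
Then $\mathcal A_k=UU^*$.

We write $[\kappa]_p$ for the $L^{p'}\to L^p$ norm of convolution with $\kappa$ on $\mathbb T\times T$. Throughout,
$$\theta=1-2/p,\qquad\text{so that}\qquad 2s_p=d\theta-2(1-\theta).$$

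### Kernel bounds

Let $\delta_N(y)=\prod_\alpha\big(N^{-1}+|\sin\frac{\langle\alpha,y\rangle}2|\big)$. Then
$$\delta_N(y)\lesssim(1+N|y-h|)^m\,\delta_N(h). \tag{4}$$
Let $\Theta(h)=N^r(1+N|h|)^{-K_0}$, where $K_0$ is as large as we please.

**Lemma 4.** *Let $F$ be a trigonometric polynomial on $T$ with frequencies $O(N)$, and let $\xi\in\mathfrak t$ with $|\xi|\lesssim1$. Then*
$$\delta_N(h)\,|F(h-i\xi)|\lesssim\int_T|(\delta F)(h'-i\xi)|\,\Theta(h-h')\,dh'.$$

*Proof.* Put $z=h-i\xi$ and $a_\alpha=\operatorname{dist}(\langle\alpha,z\rangle,2\pi\mathbb Z)$. Choose $R\in[\frac1{2N},\frac1N]$ with $|a_\alpha-R\langle\alpha,\rho\rangle|\gtrsim N^{-1}$ for all $\alpha$. For complex $\zeta$ with $|\zeta|=R$,
$$\operatorname{dist}(\langle\alpha,z+\zeta\rho\rangle,2\pi\mathbb Z)\gtrsim a_\alpha+N^{-1},$$
and hence $|\delta(z+\zeta\rho)|\gtrsim\delta_N(h)$. The maximum principle gives
$$\delta_N(h)|F(z)|\lesssim\max_{|\zeta|=R}|(\delta F)(z+\zeta\rho)|.$$
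On frequencies $O(N)$, translation by $\zeta\rho$ has a multiplier that is a uniformly smooth bump function of $\mu/N$. It is therefore convolution with a kernel that is $O(\Theta)$. ∎

**Lemma 5.** *We have*
$$\|A_\kappa\|_{2\to2}\le\|\hat\kappa\|_\infty,\qquad \|A_\kappa\|_{1\to\infty}\lesssim N^m\|\kappa/\delta_N\|_\infty .$$
*The same bounds hold for $\mathcal A_\kappa$, with $\hat\kappa$ the space-time Fourier transform.*

*Proof.* The first bound is Plancherel's theorem. By (3), the convolution kernel $\mathcal K$ of $A_\kappa$ satisfies $|\delta\mathcal K|\lesssim N^m|\kappa|*\Theta$ on $T$. Apply Lemma 4 with $\xi=0$, and then (4). ∎

### A partition of the torus

Choose a smooth even partition of unity $\{\psi_\tau\}$ on $\mathbb R/2\pi\mathbb Z$, indexed by dyadic $\tau\in[N^{-1},1]$. We require that $N^{-1}+|\sin(x/2)|\asymp\tau$ on the support of $\psi_\tau$ and that $|\psi_\tau^{(j)}|\lesssim\tau^{-j}$. Thus $\|\hat\psi_\tau\|_\infty\lesssim\tau$ and $\|\hat\psi_\tau\|_{\ell^1}\lesssim1$.

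For $\boldsymbol\tau=(\tau_\alpha)$ put
$$\psi_{\boldsymbol\tau}(y)=\frac1{|W|}\sum_{w\in W}\prod_\alpha\psi_{\tau_\alpha}(\langle\alpha,wy\rangle).$$
These $O(\log^mN)$ functions are $W$-invariant and sum to $1$.

Choose roots $\gamma_1,\dots,\gamma_r$ successively, with $\gamma_i$ minimizing $\tau_\alpha$ among the positive roots outside the span of $\gamma_1,\dots,\gamma_{i-1}$. Put $\tau_i=\tau_{\gamma_i}$, so that $\tau_1\le\dots\le\tau_r$. Set
$$D=\prod_\alpha\tau_\alpha,\qquad n_{\boldsymbol\tau}=\frac{\tau_1\cdots\tau_r}{\tau_1^r}.$$
Let $\Omega$ be the $c\tau_1$-neighbourhood of $\operatorname{supp}\psi_{\boldsymbol\tau}$, where $c$ is a small constant. It is invariant under $W$ and under $y\mapsto-y$. Since the $\gamma_i$ are linearly independent, $|\Omega|\lesssim\tau_1\cdots\tau_r$. For $c$ small enough we also have
$$\delta_N(y)\asymp D,\qquad N^{-1}+|\sin\tfrac{\langle\alpha,y\rangle}2|\gtrsim\tau_1\qquad\text{whenever }\operatorname{dist}(y,\Omega)\le2c\tau_1. \tag{5}$$

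**Lemma 6.**

1. *If $r\ge2$, then $(\tau_1\tau_2)^{m/2}\le D$.*
2. *If $G$ is simple, then $\tau_1\cdots\tau_r\le D^{r/m}$.*
3. *If $G$ is simple and $r\ge2$, then $n_{\boldsymbol\tau}^{r/4}(\tau_1\tau_2)^{m/2}\le D$.*

*Proof.* Let $m_i$ be the number of positive roots in the span of $\gamma_1,\dots,\gamma_i$. Put $x_i=\tau_i/\tau_{i+1}\le1$, with $\tau_{r+1}=1$. By the choice of the $\gamma_i$,
$$D\ge\prod x_i^{m_i},\qquad \tau_1\tau_2=\prod x_i^{\min(i,2)},\qquad \tau_1\cdots\tau_r=\prod x_i^{i},\qquad n_{\boldsymbol\tau}=\prod x_i^{i-r}.$$
Part 1 follows from $m_1=1\le m/2$ and $m_i\le m$.

If $G$ is simple, $W$ acts irreducibly, so $\sum_\alpha|\alpha|^{-2}\alpha\otimes\alpha=\frac mr\,\mathrm{Id}$. Taking the trace against the projection onto the span of $\gamma_1,\dots,\gamma_i$ gives $m_i\le mi/r$. This proves part 2.

For part 3 we need
$$m_i+\frac{r(r-i)}4\le\frac m2\min(i,2).$$
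Every path in the Dynkin diagram, including a single vertex, gives a positive root, so $m\ge r(r+1)/2$. For $i=1$ we have $1+r(r-1)/4\le r(r+1)/4\le m/2$. For $i\ge2$, use $m_i\le mi/r$ and $r/4\le m/r$. ∎

## 3. The transference inequality

**Proposition 7.** *Let $\kappa$ be bounded, $W$-invariant and supported in $\mathbb T\times\operatorname{supp}\psi_{\boldsymbol\tau}$. For $2\le p<\infty$ and $\varepsilon>0$,*
$$\|\mathcal A_\kappa\|_{p'\to p}\lesssim_\varepsilon N^\varepsilon\Big(\frac{N^m}D\Big)^{\theta}\,n_{\boldsymbol\tau}^{1/p}\,[\kappa]_p .$$

Fix a small $\varepsilon>0$ and an integer $K$ with $\varepsilon(K-m)\ge4m$. We may take $N$ large in terms of $\varepsilon$. Put
$$\sigma=\max(N^{-1},N^{-2\varepsilon}\tau_1),\qquad L=N\sigma\ge1,\qquad \mathsf q=\exp(-i\sigma\rho)\in G_{\mathbb C}.$$

### Step 1. An exact factorization

Let
$$J(\mu)=\prod_\alpha\frac{\sinh(\sigma\langle\alpha,\mu\rangle)}{\sigma\langle\alpha,\mu\rangle}.$$
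Weyl's character and denominator formulas give $\chi_\mu(\mathsf q^2)/d_\mu=J(\mu)/J(\rho)$. The element $\mathsf q$ acts as a positive operator in each irreducible unitary representation. Schur orthogonality in $a$ and then in $b$ therefore gives the Gutzmer formula
$$\iint_{G\times G}f_\mu(a\mathsf qb)\,\overline{f'_\nu(a\mathsf qb)}\,da\,db=\frac{J(\mu)}{J(\rho)}\,\langle f_\mu,f'_\nu\rangle. \tag{6}$$

Fix a smooth radial $\eta_0\ge0$ on $\mathfrak t$, supported in $|y|\le c$, with $\hat\eta_0\ge0$ and $\hat\eta_0(0)=1$. Define $\eta$ on $T$ by $\hat\eta(\mu)=\hat\eta_0(\sigma\mu)$. It is a probability density supported in $|y|\le c\sigma$, and $\|\eta\|_2^2\lesssim\sigma^{-r}$.

Put $E_\mu(y)=\sum_we^{i\langle\mu,wy\rangle}$ and
$$\beta(\mu)=\int_T\eta|E_\mu|^2=|W|\sum_w\hat\eta_0(\sigma(\mu-w\mu))\ge|W|,\qquad c_\mu=\varphi_N(\mu)\Big(\frac{J(\rho)}{J(\mu)\beta(\mu)}\Big)^{1/2}.$$
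These are $W$-invariant in $\mu$. Define
$$\mathcal Vf(y;a,b)=\sum_{\mu\in P_+}c_\mu E_\mu(y)f_\mu(a\mathsf qb).$$
On functions of $(t,x)$ we let $\mathcal V$ act at each fixed $t$.

Since $\kappa$ is $W$-invariant, $\kappa(t)*E_\mu=\widehat{\kappa(t)}(\mu)E_\mu$. On the support of $\eta$, a convolution with $\kappa$ only involves values at $y\in\Omega$. Hence (6) yields
$$\langle\mathcal A_\kappa F,F'\rangle=\iint\big\langle\kappa*(1_\Omega\mathcal VF),\ \eta\,\mathcal VF'\big\rangle_{L^2(\mathbb T\times T)}\,da\,db .$$
It follows that $|\langle\mathcal A_\kappa F,F'\rangle|\le[\kappa]_p\,\mathcal B_{p'}(F,F')$, where
$$\mathcal B_{p'}(F,F')=\iint\|1_\Omega\mathcal VF\|_{L^{p'}(\mathbb T\times T)}\,\|\eta\,\mathcal VF'\|_{L^{p'}(\mathbb T\times T)}\,da\,db .$$
By Cauchy–Schwarz and (6),
$$\mathcal B_2(F,F')\lesssim(|\Omega|\sigma^{-r})^{1/2}\|F\|_2\|F'\|_2\lesssim N^{r\varepsilon}n_{\boldsymbol\tau}^{1/2}\|F\|_2\|F'\|_2. \tag{7}$$
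We shall prove
$$\mathcal B_1(F,F')\lesssim N^mD^{-1}\|F\|_1\|F'\|_1. \tag{8}$$

The quantity $\mathcal B_{p'}$ is the norm of the bilinear expression $(1_\Omega\mathcal VF)\otimes(\eta\mathcal VF')$ in $L^1\big(G^2;L^{p'}((\mathbb T\times T)^2)\big)$. So bilinear complex interpolation [BL, Theorems 4.4.1 and 5.1.2] between (7) and (8) proves the proposition.

To reduce (8) to a kernel estimate, write
$$\mathcal Vf(y;a,b)=\int_G f(x)\,\omega_y(bx^{-1}a)\,dx,\qquad \omega_y(u)=\sum_{\mu\in P_+}c_\mu E_\mu(y)d_\mu\chi_\mu(u\mathsf q).$$
Put
$$\Phi(u)=\int_\Omega|\omega_y(u)|\,dy,\qquad \Phi_0(u)=\int_T\eta(y)|\omega_y(u)|\,dy .$$
We must bound $\iint\Phi(bx_1^{-1}a)\Phi_0(bx_2^{-1}a)\,da\,db$ uniformly in $x_1,x_2$. Substituting $u=bx_2^{-1}a$, we see that (8) follows from
$$\sup_{x\in G}\int_G\Phi_0(u)\int_G\Phi(bxb^{-1}u)\,db\,du\lesssim\frac{N^m}D. \tag{9}$$

### Step 2. Geometry

Let $\mathsf B\subset G_{\mathbb C}$ be the positive Borel subgroup, with Lie algebra $\mathfrak b$. For $g\in G$, write the Iwasawa decomposition of $\mathsf qg$ as
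$$\mathsf qg=\tilde g\,e^{-i\xi(g)}n(g),\qquad \tilde g\in G,\quad\xi(g)\in\mathfrak t,\quad n(g)\in\mathsf B\text{ unipotent}.$$
By smoothness, $\operatorname{dist}(\tilde g,g)+|\xi(g)|\lesssim\sigma$. Define
$$\Xi:G/T\times T\to G,\qquad \Xi(g,h)=g\,e^h\,\tilde g^{-1}.$$
If $u=\Xi(g,h)$, then $g^{-1}u\mathsf qg=e^{h-i\xi(g)}n(g)$. Therefore
$$\chi_\mu(u\mathsf q)=\chi_\mu(e^{h-i\xi(g)}),\qquad \operatorname{dist}(u,ge^hg^{-1})\lesssim\sigma. \tag{10}$$
Conversely, suppose that $u\in G$ and $u\mathsf q$ fixes $g\mathsf B\in G_{\mathbb C}/\mathsf B=G/T$. Then $g^{-1}u\tilde g\in\mathsf B\cap G=T$, so $u=\Xi(g,h)$ for some $h$.

For $\ell=(\ell_\alpha)\in[-1,1]^m$, put $\xi_\ell=\frac\sigma2\sum\ell_\alpha\alpha$. Let $d\ell$ be normalized Lebesgue measure on this cube.

**Lemma 8.**

*(a) Every $\xi(g)$ is of the form $\xi_\ell$, and $\int_G\Psi(\xi(g))\,dg\asymp\int\Psi(\xi_\ell)\,d\ell$ for all continuous $\Psi\ge0$.*

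*(b) The map $\Xi$ is onto, and its Jacobian is comparable to $|\delta(h-i\xi(g))|^2$.*

*(c) Let $X\in\mathfrak t$ satisfy $|\sin\frac{\langle\alpha,X\rangle}2|\ge\tau>0$ for all $\alpha$. Let $\mathsf q'\in G_{\mathbb C}$ lie within $c_0\tau$ of the identity, where $c_0$ is a small constant. Then there is a diffeomorphism $b\mapsto g(b)$ of $G$, with Jacobian at least $1/2$, such that $be^Xb^{-1}\mathsf q'$ fixes $g(b)\mathsf B$.*

*Proof.* (a) This is a special case of the known law of the Iwasawa projection; compare [Du]. Let $v$ be a unit highest weight vector in the representation $\pi$ of highest weight $\nu$. Then $\|\pi(\mathsf qg)v\|^2=e^{2\langle\nu,\xi(g)\rangle}$. Schur orthogonality gives
$$\int_Ge^{2\langle\nu,\xi(g)\rangle}dg=\frac{J(\nu+\rho)}{J(\rho)}=\int e^{2\langle\nu,\xi_\ell\rangle}\,\frac{e^{2\langle\rho,\xi_\ell\rangle}}{J(\rho)}\,d\ell .$$
The functions $e^{2\langle\nu,\cdot\rangle}$, with $\nu$ a dominant weight, span a unital algebra that separates points. By Stone–Weierstrass, the law of $\xi(g)$ is the law of $\xi_\ell$ multiplied by the density $e^{2\langle\rho,\xi\rangle}/J(\rho)\asymp1$. In particular the two laws have the same support.

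(b) Every element of $G_{\mathbb C}$ has a fixed point on $G_{\mathbb C}/\mathsf B$, so $\Xi$ is onto.

Vary $g$ to $ge^{sY}$, with $Y\perp\mathfrak t$, and vary $h$ to $h+sH$. To first order $\tilde g$ becomes $\tilde ge^{sY'}$, where $Y'\equiv\operatorname{Ad}(e^{-i\xi}n)Y \pmod{\mathfrak b}$. Up to left and right translations, the differential of $\Xi$ is
$$(Y,H)\mapsto Y+H-\operatorname{Ad}(e^h)Y'.$$
This is the identity on $\mathfrak t$. On $\mathfrak g/\mathfrak t\cong\mathfrak g_{\mathbb C}/\mathfrak b$ it induces $1-\operatorname{Ad}(e^{h-i\xi}n)$. Its real determinant is $\prod_\alpha|1-e^{-i\langle\alpha,h-i\xi\rangle}|^2\asymp|\delta(h-i\xi)|^2$.

(c) Use the chart $Z\mapsto e^Z\mathsf B$, with $Z$ in the unit ball of the sum of the negative root spaces. In this chart $e^X$ acts by $\operatorname{Ad}(e^X)$. The element $b^{-1}\mathsf q'b$ acts by $Z\mapsto Z+\mathcal E(b,Z)$, where $\|\mathcal E\|_{C^1}\lesssim c_0\tau$ jointly in $(b,Z)$. The fixed point equation for $e^Xb^{-1}\mathsf q'b$ is
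$$Z=(\operatorname{Ad}(e^{-X})-1)^{-1}\mathcal E(b,Z).$$
The inverse has norm $O(1/\tau)$. By the contraction principle and the implicit function theorem, there is a solution $Z(b)$ with $\|Z\|_{C^1}\lesssim c_0$. Let $g(b)$ be the compact Iwasawa component of $be^{Z(b)}$. This map is $O(c_0)$-close to the identity in $C^1$, which proves the claim. ∎

### Step 3. A Fourier estimate

Put
$$S_\xi(h)=\sum_{\mu\in P}c_\mu d_\mu e^{\langle\mu,\xi\rangle}e^{i\langle\mu,h\rangle},\qquad \Psi(\xi)=\int_T|S_\xi(h)|\,(1+|h|/\sigma)^K\,dh .$$

**Lemma 9.** *We have*
$$\sup_g\Psi(\xi(g))\lesssim\sigma^{-m}L^{3m/2},\qquad\int_G\Psi(\xi(g))\,dg\lesssim\sigma^{-m}L^{m/2}.$$

*Proof.* By Lemma 8(a), it suffices to show that
$$\Psi(\xi_\ell)\lesssim\sigma^{-m}\prod_\alpha(1-|\ell_\alpha|+L^{-1})^{-3/2}. \tag{11}$$
Up to a bounded constant factor, the coefficient of $S_{\xi_\ell}$ at $\mu$ is
$$\sigma^{-m}\beta(\mu)^{-1/2}\prod_\alpha M_{\ell_\alpha}(\sigma\langle\alpha,\mu\rangle),\qquad M_l(x)=x\Big(\frac x{\sinh x}\Big)^{1/2}e^{lx/2}\varphi(x/L).$$
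Let $\mathcal W$ be the Banach algebra of Fourier transforms of measures $\nu$ on $\mathfrak t$, with norm $\int(1+|y|)^Kd|\nu|$. We bound each factor in $\mathcal W$, as a function of $v=\sigma\mu$.

Let $|l|\le1$ and $a=1-|l|+L^{-1}$. Then for all $j$,
$$|M_l^{(j)}(x)|\lesssim_j(1+|x|)^{3/2-j}e^{-a|x|/4}.$$
Decomposing dyadically in $1+|x|$ gives, for some constant $c'>0$,
$$\|M_l(\langle\alpha,\cdot\rangle)\|_{\mathcal W}\lesssim\sum_{j\ge0}2^{3j/2}e^{-c'a2^j}\lesssim a^{-3/2}.$$

For the remaining factor put $g_w(v)=\hat\eta_0(v-wv)\ge0$ and $\Upsilon(x)=(1+x)^{-1/2}$. The fundamental theorem of calculus in each $g_w$ gives
$$|W|^{1/2}\beta^{-1/2}=\Upsilon\Big(\sum_{w\ne1}g_w\Big)=\sum_{S\subset W\setminus\{1\}}\Big(\prod_{w\in S}g_w\Big)\int_{[0,1]^S}\Upsilon^{(|S|)}\Big(\sum_{w\in S}x_wg_w\Big)dx .$$
The term indexed by $S$ depends only on the component of $v$ orthogonal to the common fixed space of $S$. It is a Schwartz function of that component, because $\sum_{w\in S}|v-wv|$ is a norm there. So each term is a fixed element of $\mathcal W$.

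Multiply these bounds, dilate the resulting measure by $\sigma$, and push it forward to $T$. This gives (11). ∎

### Step 4. Proof of (9)

Let $u=\Xi(g,h)$ and $\xi=\xi(g)$. By (3) and (10),
$$\delta(h-i\xi)\,\omega_y(u)=\sum_wS_\xi(h+wy). \tag{12}$$

We first bound $\Phi_0$. We have $|\delta(h-i\xi)|\lesssim(\sigma+|h|)^m$ and $\operatorname{dist}(u,1)\lesssim\sigma+|h|$. Also $|y|\le c\sigma$ on the support of $\eta$. The area formula, Lemma 8(b), (12) and Lemma 9 give
$$\int_G\Phi_0(u)\Big(1+\frac{\operatorname{dist}(u,1)}\sigma\Big)^{K-m}du\lesssim\sigma^m\int_G\Psi(\xi(g))\,dg\lesssim L^{m/2}. \tag{13}$$

Next, Lemma 4 gives $\delta_N(h)|\omega_y(u)|\lesssim\sum_w(|S_\xi|*\Theta)(h+wy)$. Integrate over $y\in\Omega$, using $\sigma\ge N^{-1}$ and $-w\Omega=\Omega$. We obtain
$$\Phi(\Xi(g,h))\lesssim\delta_N(h)^{-1}\Big(1+\frac{\operatorname{dist}(h,\Omega)}\sigma\Big)^{-K}\Psi(\xi(g)). \tag{14}$$

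Suppose first that $\sigma=N^{-1}$, so that $L=1$. Then (4), (5), (14) and Lemma 9 give $\|\Phi\|_\infty\lesssim N^m/D$. By (13), $\|\Phi_0\|_1\lesssim1$, and (9) follows.

Now suppose that $\sigma=N^{-2\varepsilon}\tau_1>N^{-1}$. We may take $x=e^X$ with $X\in\mathfrak t$. By (14) and Lemma 9, $\|\Phi\|_\infty\lesssim N^{3m}$. By (13) and the choice of $K$, the $u$ with $\operatorname{dist}(u,1)>N^\varepsilon\sigma$ contribute $O(1)$ to (9).

Fix $u$ with $\operatorname{dist}(u,1)\le N^\varepsilon\sigma=N^{-\varepsilon}\tau_1$. The distance between two conjugacy classes equals the distance between the corresponding $W$-orbits in $T$. So, by (10),
$$be^Xb^{-1}u=\Xi(g,h)\quad\Longrightarrow\quad\operatorname{dist}(h,WX)\lesssim N^{-\varepsilon}\tau_1 .$$

If $\operatorname{dist}(X,\Omega)>c\tau_1$, then $\operatorname{dist}(h,\Omega)\gtrsim\tau_1$. By (14), $\Phi(be^Xb^{-1}u)\lesssim N^{3m-2\varepsilon K}$, and the contribution to (9) is again $O(1)$.

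If $\operatorname{dist}(X,\Omega)\le c\tau_1$, then $\delta_N(h)\asymp D$ by (5). Since $\tau_1>N^{2\varepsilon-1}$, (5) also gives $|\sin\frac{\langle\alpha,X\rangle}2|\gtrsim\tau_1$ for all $\alpha$. So Lemma 8(c) applies with $\mathsf q'=u\mathsf q$, and $be^Xb^{-1}u=\Xi(g(b),h(b))$ for some $h(b)$. By (14) and Lemma 9,
$$\int_G\Phi(be^Xb^{-1}u)\,db\lesssim D^{-1}\int_G\Psi(\xi(g(b)))\,db\lesssim D^{-1}\sigma^{-m}L^{m/2}.$$
Integrating against $\Phi_0$ and using (13), we get the bound $D^{-1}\sigma^{-m}L^m=N^m/D$. This proves (9), and with it Proposition 7. ∎

## 4. Strichartz estimates with an $\varepsilon$-loss

In Sections 4 and 5 we assume $r\ge2$. We use two known facts about the torus.

The first is the Strichartz estimate of Bourgain and Demeter [BD, Theorem 2.4 and Remark 2.5]. In $TT^*$ form it reads
$$[k]_{p_0}\lesssim_\varepsilon N^\varepsilon,\qquad p_0=2+4/r. \tag{15}$$

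The second is Weyl's inequality ([B2, Lemma 3.18] and [Z1, Lemma 7.4]). If $(a,q)=1$, $1\le q\le N$ and $|\frac t{2\pi}-\frac aq|\le\frac1{qN}$, then
$$|k(t,y)|\lesssim N^r\Big(q\big(1+N^2|\tfrac t{2\pi}-\tfrac aq|\big)\Big)^{-r/2}.$$
Define
$$H(t)=\min_{a\in\mathbb Z,\ q\ge1}q\big(1+N^2|\tfrac t{2\pi}-\tfrac aq|\big),\qquad\mathcal M_R=\{t\in\mathbb T:H(t)\le R\}.$$
Dirichlet's approximation theorem and a count of arcs give
$$|k(t,y)|\lesssim N^rH(t)^{-r/2},\qquad|\mathcal M_R|\lesssim R^2/N^2. \tag{16}$$

**Lemma 10.** *We have $[k\psi_{\boldsymbol\tau}]_{p_0}\lesssim_\varepsilon N^\varepsilon$ and $[k\psi_{\boldsymbol\tau}]_2\lesssim_\varepsilon N^\varepsilon\tau_1\tau_2$.*

*Proof.* Multiplying a kernel by a character does not change $[\cdot]_p$. So each factor $\psi_{\tau_\alpha}(\langle\alpha,wy\rangle)$ increases $[\cdot]_p$ by at most a constant factor. The first bound now follows from (15).

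For the second bound it suffices to estimate the Fourier coefficients of
$$k(t,y)\,\psi_{\tau_1}(\langle\gamma_1,y\rangle)\,\psi_{\tau_2}(\langle\gamma_2,y\rangle).$$
The coefficient at $(-n,\mu)$ is at most a constant times
$$\tau_1\tau_2\cdot\#\{\nu\in\mu+\mathbb Z\gamma_1+\mathbb Z\gamma_2:\ |\nu|^2=n,\ |\nu|\lesssim N\}.$$
Such a $\nu$ is determined by its projection to the plane of $\gamma_1,\gamma_2$. This projection has a prescribed length $O(N)$, and it lies in one of finitely many fixed rank-two lattices with rational inner products. By the divisor bound for positive definite binary quadratic forms, there are $O(N^\varepsilon)$ possibilities. ∎

**Proposition 11.** *Let $p_*=p_c$ if $G$ is simple, and $p_*=2+8/d$ otherwise. Then*
$$\|Uf\|_{L^{p_*}(\mathbb T\times G)}\lesssim_\varepsilon N^{s_{p_*}+\varepsilon}\|f\|_2 .$$

*Proof.* **Simple groups.** The values of $\theta$ at $p_0$ and $p_c$ are
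$$\theta_0=\frac2{r+2},\qquad\theta_c=\frac2{m+r+2}.$$
Note that $1/p_0=r\theta_0/4$ and $1-\theta_c/\theta_0=m\theta_c/2$. Proposition 7 and Lemmas 5 and 10 give
$$\|\mathcal A_{k\psi_{\boldsymbol\tau}}\|_{p_0'\to p_0}\lesssim N^\varepsilon\big(N^mD^{-1}n_{\boldsymbol\tau}^{r/4}\big)^{\theta_0},\qquad\|\mathcal A_{k\psi_{\boldsymbol\tau}}\|_{2\to2}\lesssim N^\varepsilon\tau_1\tau_2 .$$
By Riesz–Thorin and Lemma 6(3),
$$\|\mathcal A_{k\psi_{\boldsymbol\tau}}\|_{p_c'\to p_c}\lesssim N^\varepsilon\big(N^mD^{-1}n_{\boldsymbol\tau}^{r/4}(\tau_1\tau_2)^{m/2}\big)^{\theta_c}\le N^{m\theta_c+\varepsilon}.$$
Sum over $\boldsymbol\tau$, and use $m\theta_c=2s_{p_c}$ and $\mathcal A_k=UU^*$.

**General groups.** At $p=2+8/d$ we have $1-\theta=d\theta/4$ and $2s_p=d\theta/2$. Put $R_1=N\sqrt{\tau_1\tau_2}$. Split $\mathbb T$ into $\mathbb T\setminus\mathcal M_{R_1}$ and the sets $\mathcal M_R\setminus\mathcal M_{R/2}$, where $R=2^{-j}R_1\ge1$ and $j\ge0$.

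Let $\kappa$ be the restriction of $k\psi_{\boldsymbol\tau}$ to $t\in\mathcal M_R\setminus\mathcal M_{R/2}$. The Fourier coefficients of $k(t)\psi_{\boldsymbol\tau}$ are $O(1)$ for each $t$. So Lemma 5 and (16) give
$$\|\mathcal A_\kappa\|_{2\to2}\lesssim R^2/N^2,\qquad\|\mathcal A_\kappa\|_{1\to\infty}\lesssim N^{m+r}R^{-r/2}D^{-1}.$$
The piece on $\mathbb T\setminus\mathcal M_{R_1}$ obeys the same bounds with $R=R_1$, up to a factor $N^\varepsilon$. For its $L^2$ bound, subtract the other pieces from $k\psi_{\boldsymbol\tau}$ and use Lemma 10.

By interpolation and Lemma 6(1), every piece has $L^{p'}\to L^p$ norm
$$\lesssim N^\varepsilon\big(N^{d/2}D^{-1}(R/N)^m\big)^\theta\le N^{d\theta/2+\varepsilon}.$$
There are $O(\log^{m+1}N)$ pieces, so we may sum. ∎

## 5. Removing the $\varepsilon$-loss

**Lemma 12.** *If $p>p_c$, there is an $a>2/p$ such that*
$$\|A_{k(t)}\|_{p'\to p}\lesssim N^{d\theta}H(t)^{-a}.$$

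*Proof.* First consider a simple group of any rank, including rank one. Put $H=H(t)$ and $X=\prod_\alpha N\tau_\alpha=N^mD$. By Lemma 5, Lemma 6(2) and (16),
$$\|A_{k(t)\psi_{\boldsymbol\tau}}\|_{1\to\infty}\lesssim N^dH^{-r/2}X^{-1},$$
$$\|A_{k(t)\psi_{\boldsymbol\tau}}\|_{2\to2}\lesssim\min\big(1,\|k(t)\psi_{\boldsymbol\tau}\|_1\big)\lesssim\min\big(1,H^{-r/2}X^{r/m}\big).$$
Let $0<b<\min(1-\theta,m\theta/r)$. Interpolation gives
$$\|A_{k(t)\psi_{\boldsymbol\tau}}\|_{p'\to p}\lesssim N^{d\theta}H^{-r(\theta+b)/2}X^{-\theta+br/m}.$$
The exponent of $X$ is negative, so the sum over $\boldsymbol\tau$ is a product of convergent geometric series. Thus the stated inequality holds for every $a<\frac12\min(r,(m+r)\theta)$.

In general, $A_{k(t)}$ is the tensor product of these operators over the simple factors, and their $L^{p'}\to L^p$ bounds multiply by Minkowski's inequality. So the inequality holds for every
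$$a<a_0:=\frac12\sum_l\min\Big(r_l,\ \frac{d_l+r_l}2\,\theta\Big).$$
It remains to check that $a_0>1-\theta=2/p$. There are three cases.

- If every minimum is attained by its second entry, then $a_0=(d+r)\theta/4$. This exceeds $1-\theta$ exactly when $p>p_c$.
- If some minimum equals $r_l\ge2$, then $a_0\ge1$.
- If some minimum equals $r_l=1$, then $\theta\ge1/2$. Since $r\ge2$ there is another factor, so $a_0>1/2\ge1-\theta$. ∎

The next lemma is essentially due to Bourgain [B1]. We include the proof.

**Lemma 13.** *Given $p>2$ and $\varepsilon>0$, there is an $\varepsilon_0>0$ such that*
$$\|1_{\mathcal M_R}*g\|_{L^p(\mathbb T)}\lesssim R^\varepsilon(R/N^2)^{2/p}\|g\|_{L^{p'}(\mathbb T)}\qquad\text{for }1\le R\le N^{\varepsilon_0}.$$

*Proof.* Let $\phi\ge0$ be a Schwartz function with $\phi\ge1$ on $[-1,1]$ and $\hat\phi$ compactly supported. For dyadic $Q\le R$, put $M=QN^2/R$ and
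$$\Gamma(t)=\sum_{Q\le q<2Q}\ \sum_{a\in\mathbb Z,\ (a,q)=1}\phi\big(M(\tfrac t{2\pi}-\tfrac aq)\big).$$
The sum of these $O(\log2R)$ functions dominates $1_{\mathcal M_R}$, so it suffices to treat one of them.

Let $B$ be a large integer, and choose $\varepsilon_0$ so small that $Q^B\le M$. The fractions are $(2Q)^{-2}$-separated, so $\|\Gamma\|_\infty\lesssim1$.

Let $d_Q(n)$ count the positive divisors of $n$ below $2Q$. The Ramanujan sum modulo $q$ at $n$ has absolute value at most $\sum_{e\mid(q,n)}e$. Hence $\hat\Gamma$ is supported in $|n|\lesssim M$, and
$$|\hat\Gamma(n)|\lesssim\frac QM\,d_Q(n)=\frac R{N^2}\,d_Q(n).$$
Moreover, by the divisor bound,
$$\sum_{|n|\lesssim M}d_Q(n)^B\lesssim\sum_{e_1,\dots,e_B<2Q}\Big(1+\frac M{\operatorname{lcm}(e_1,\dots,e_B)}\Big)\lesssim_BMQ .$$

Write $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_2$ contains the frequencies with $d_Q(n)>R^{\varepsilon/2}$. Then
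$$\|\Gamma_2\|_\infty\lesssim R^{2-\varepsilon(B-1)/2},\qquad\|\hat\Gamma_2\|_\infty\lesssim R^2N^{-2}.$$
For large $B$ we also have
$$\|\Gamma_1\|_\infty\lesssim1,\qquad\|\hat\Gamma_1\|_\infty\lesssim R^{1+\varepsilon/2}N^{-2}.$$
Apply Riesz–Thorin to each part, and take $B$ large in terms of $p$ and $\varepsilon$. ∎

### Proof of the upper bounds in Theorems 1 and 2

Let $p>p_1>p_*$, and note that $p_*\ge p_c$. Let $\|f\|_2=1$ and $u=Uf$, so that $\|u\|_\infty\lesssim N^{d/2}$. For $\Lambda\ge1$ put $Y=\{|u|>N^{d/2}/\Lambda\}$. We claim that
$$|Y|\lesssim\Lambda^{p_1}N^{-d-2}. \tag{17}$$

Let $F=1_Yu/|u|$ and $g(t)=\|F(t)\|_{L^{p_1'}(G)}$. Then
$$N^d\Lambda^{-2}|Y|^2\le|\langle u,F\rangle|^2\le\langle\mathcal A_kF,F\rangle .$$
By Lemma 5 and (16), the kernel of $A_{k(t)}$ is $O(N^dH(t)^{-r/2})$. Put $R_0=C\Lambda^{4/r}$ with $C$ large. Then the times with $H(t-t')>R_0$ contribute at most half of the left side.

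On the remaining times apply Lemma 12 at $p_1$. We get
$$N^d\Lambda^{-2}|Y|^2\lesssim N^{d(1-2/p_1)}\sum_{\substack{1\le R\le2R_0\\ R\text{ dyadic}}}R^{-a}\,\langle1_{\mathcal M_R}*g,g\rangle .$$
Now use Lemma 13 with $\varepsilon<a-2/p_1$. It applies when $\Lambda\le N^{\varepsilon_1}$, for a suitable $\varepsilon_1>0$, and gives
$$N^d\Lambda^{-2}|Y|^2\lesssim N^{d-2(d+2)/p_1}|Y|^{2/p_1'}.$$
This is (17).

If instead $\Lambda>N^{\varepsilon_1}$, Proposition 11 and Chebyshev's inequality give $|Y|\lesssim_\varepsilon N^\varepsilon\Lambda^{p_*}N^{-d-2}$. Taking $\varepsilon=\varepsilon_1(p_1-p_*)$ gives (17) again.

Summing (17) over dyadic $\Lambda$ yields $\|Uf\|_p\lesssim N^{s_p}\|f\|_2$. If $f$ has frequencies at most a small multiple of $N$, then $|Uf|=|e^{it\Delta}f|$. The Littlewood–Paley inequality [BGT, Corollary 2.3] now gives (1) with $s=s_p$ for all $p>p_*$.

Finally, let $G$ be simple and $2\le p\le p_c$. Interpolating Proposition 11 with conservation of the $L^2$ norm gives
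$$\|Uf\|_p\lesssim_\varepsilon N^{m(\frac12-\frac1p)+\varepsilon}\|f\|_2 .$$
Summing over dyadic frequencies proves the upper bound in Theorem 1(b). ∎

## 6. Sharpness

The two examples are standard; see [M, Z2]. Here $G$ is any compact connected semisimple group.

First, let $f=\sum_{|\mu|\le N}d_\mu\chi_\mu$, summed over the irreducible representations of $G$. Then $\|f\|_2\asymp N^{d/2}$. We have $|e^{it\Delta}f(x)|\gtrsim N^d$ for $|t|\le cN^{-2}$ and $\operatorname{dist}(x,1)\le cN^{-1}$. Hence (1) forces $s\ge s_p$.

Second, let $v$ be a unit highest weight vector of the representation $\pi$ of highest weight $2\rho$, and put $\zeta(x)=\langle\pi(x)v,v\rangle$. Then $\zeta^n$ is a matrix coefficient of the irreducible representation of highest weight $2n\rho$. It is therefore an eigenfunction of frequency $\asymp n$.

Since $2\rho$ is regular, the map $xT\mapsto[\pi(x)v]$ embeds $G/T$ in projective space. Therefore $1-|\zeta(x)|^2\asymp\operatorname{dist}(x,T)^2$. As $T$ has codimension $2m$, we get $\|\zeta^n\|_p\asymp n^{-m/p}$. Hence (1) forces $s\ge m(\frac12-\frac1p)$.

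This number exceeds $s_p$ exactly when $p<p_c$. The proofs of Theorems 1 and 2 are complete. ∎

## 7. Proof of Theorem 3

Choose $N\asymp\lambda$ so that $\varphi_N(\mu)=1$ whenever $|\mu|^2=n:=\lambda^2+|\rho|^2$.

**(a)** The projection $f\mapsto f_\mu$ is $A_{E_\mu}$. Since $|E_\mu|\le|W|$, Lemmas 5 and 6(2) give
$$\|A_{E_\mu\psi_{\boldsymbol\tau}}\|_{1\to\infty}\lesssim N^m/D,\qquad \|A_{E_\mu\psi_{\boldsymbol\tau}}\|_{2\to2}\lesssim D^{r/m}.$$
Therefore
$$\|A_{E_\mu}\|_{p'\to p}\lesssim N^{m\theta}\sum_{\boldsymbol\tau}D^{e},\qquad e=\frac{r(1-\theta)}m-\theta .$$
If $p<\frac{2(d+r)}{d-r}$, then $e>0$ and the bound is $O(N^{m\theta})$. If $p>\frac{2(d+r)}{d-r}$, then $e<0$ and the bound is $O(N^{m\theta-me})=O(N^{2m-2d/p})$. The $TT^*$ argument gives (a).

**(b)** The projection onto the eigenspace is $A_\kappa$, where $\kappa(y)=\sum_{|\mu|^2=n}e^{i\langle\mu,y\rangle}$. The count in the proof of Lemma 10 gives $\|\widehat{\kappa\psi_{\boldsymbol\tau}}\|_\infty\lesssim N^\varepsilon\tau_1\tau_2$. Slicing the sphere by $O(N^{r-2})$ parallel lattice planes, the same count gives $\|\kappa\|_\infty\lesssim N^{r-2+\varepsilon}$.

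At $p=2+8/(d-r)$ we have $\theta=2/(m+2)$ and $1-\theta=m\theta/2$. By Lemmas 5 and 6(1),
$$\|A_{\kappa\psi_{\boldsymbol\tau}}\|_{p'\to p}\lesssim N^\varepsilon\big(N^{m+r-2}D^{-1}(\tau_1\tau_2)^{m/2}\big)^\theta\le N^{d-2-2d/p+\varepsilon}.$$
Summing over $\boldsymbol\tau$ proves (b) at this exponent. For larger $p$, interpolate with the bound $\|A_\kappa\|_{1\to\infty}\lesssim N^{d-2+\varepsilon}$ from Lemma 5. ∎
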